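\documentclass[11pt,a4paper,reqno]{amsproc}
\usepackage[british]{babel}
\usepackage{a4wide}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=red,linktocpage]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\defeq}{\mathrel{\mathop:}=}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\setlist{noitemsep}

\title[Choquet--Deny Polish groups]{The Choquet--Deny property and\\ Poisson boundaries of Polish groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which metrizable flows of a Polish group are factors of the Poisson boundary of a non-degenerate random walk. From this we obtain a characterization of the Choquet--Deny Polish groups, those on which all such walks have trivial boundary. It extends the theorem of Jaworski and Frisch--Hartman--Tamuz--Vahidi Ferdowsi from countable groups to all Polish groups. We prove that every Choquet--Deny Polish group is strongly amenable and admits a complete compatible left-invariant metric. For groups with a compatible bi-invariant metric, the criterion is a metric form of the infinite conjugacy class condition. As an application, the unitary group of a von Neumann algebra with separable predual is Choquet--Deny if and only if the algebra is finite of type~I.
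\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A random walk on a group is \emph{Liouville} if its bounded harmonic functions are constant, that is, if its Poisson boundary is a point. There are two basic questions about this property: on which groups is \emph{some} non-degenerate random walk Liouville, and on which groups is \emph{every} such walk Liouville? The answer to the first is amenability. This was shown by Kaimanovich and Vershik~\cite{KV} for countable groups and by Rosenblatt~\cite{Rosenblatt} for $\sigma$-compact locally compact groups. Schneider and Thom~\cite{ST} proved it for all second-countable groups, as a first step towards a boundary theory for the large Polish groups of Ramsey theory, ergodic theory and operator algebra. Our subject is the second question, for arbitrary Polish groups.

The groups in question are named after Choquet and Deny~\cite{CD}, who treated the abelian case. The countable case was settled by Jaworski~\cite{Jaworski} and by Frisch, Hartman, Tamuz and Vahidi Ferdowsi~\cite{FHTV}: \emph{a countable group is Choquet--Deny if and only if it has no ICC quotient}. Here a group is ICC if it is non-trivial and all its non-trivial conjugacy classes are infinite. Jaworski and Raja~\cite{JR} obtained criteria for a class of totally disconnected locally compact groups. Recently B\'enard and Frisch~\cite{BF} classified the connected Choquet--Deny Lie groups, finding that most nilpotent ones are not among them, and asked for a common criterion for locally compact groups. A second problem was raised in~\cite{FHTV}. By~\cite{FTV}, the countable groups without ICC quotients are also exactly the \emph{strongly amenable} ones, those without non-trivial minimal proximal flows. The two classifications were proved separately, and the authors of~\cite{FHTV} ask whether a deeper connection lies behind the coincidence.

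We approach both problems by describing all metrizable factors of Poisson boundaries. Our central result (Theorem~\ref{theorem:factors}) is that \emph{a metrizable flow of a Polish group is a factor of the Poisson boundary of a non-degenerate random walk if and only if it is generically proximal}. Generic proximality (Definition~\ref{definition:generic}) is a purely topological condition, and minimal proximal flows satisfy it. So every metrizable minimal proximal flow is a factor of a Poisson boundary, which shows directly that Choquet--Deny groups are strongly amenable. The theorem also yields a characterization of the Choquet--Deny property for all Polish groups, in terms of flows and, intrinsically, in terms of pseudo-metrics on the group (Theorem~\ref{theorem:main}).

The characterization has strong consequences beyond local compactness. We prove that \emph{every Polish group without a complete compatible left-invariant metric acts faithfully on the Poisson boundary of some fully supported random walk} (Theorem~\ref{theorem:cli}). This applies to many of the standard amenable Polish groups, such as $\mathrm{Sym}(\mathbb{N})$, $\mathrm{Aut}(\mathbb{Q},{\leq})$ and $\mathrm{U}(\ell^{2})$. For groups with a compatible bi-invariant metric, the criterion reduces to a condition on length functions (Theorem~\ref{theorem:sin}), which for discrete groups is the ICC condition. Its quantitative form matters: the group of measurable maps from $[0,1]$ to the alternating group $A_{5}$ is Choquet--Deny, although no non-trivial conjugacy class in any of its quotients is precompact. Finally, we classify the von Neumann algebras with Choquet--Deny unitary group (Corollary~\ref{corollary:unitary}).

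Our construction of random walks uses two earlier ideas. The first is to control a heavy-tailed walk along the record times of its increments. It comes from~\cite{FHTV}, and was used to construct boundaries by Erschler and Kaimanovich~\cite{EK} and, in spaces of subgroups, by Cascioli, Gilabert Vio and Silva~\cite{CGS}. The second is to use fractal step distributions, so that only words in generic elements have to be controlled. It is due to B\'enard and Frisch~\cite{BF}.

Section~\ref{section:preliminaries} collects background on flows and Poisson boundaries. The factors of Poisson boundaries are determined in Section~\ref{section:generic}, and the Choquet--Deny property is characterized in Section~\ref{section:cd}. Section~\ref{section:cli} treats groups without a complete left-invariant metric, and Section~\ref{section:sin} treats groups with a bi-invariant one, together with the application to unitary groups.

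\section{Flows and Poisson boundaries}\label{section:preliminaries}

Throughout, $G$ is a Polish group with neutral element $e$. A \emph{flow} is a non-empty compact Hausdorff space with a continuous action of $G$. It is \emph{trivial} if it is a singleton. A \emph{factor} of a flow is an image of it under a continuous equivariant map to another flow. A flow $X$ is \emph{minimal} if all orbits are dense, and \emph{proximal} if every orbit closure in $X \times X$ meets the diagonal. In a minimal proximal flow, every finite set can be moved into every non-empty open set. The group $G$ is \emph{strongly amenable} if its minimal proximal flows are trivial; see~\cite{GlasnerBook}.

A set $H$ of functions on $G$ is \emph{right-uniformly equicontinuous} if $\vert f(ux)-f(x) \vert \to 0$ as $u \to e$, uniformly in $f \in H$ and $x \in G$. The space $\mathrm{RUCB}(G)$ consists of the bounded $f \colon G \to \mathbb{C}$ for which $\{f\}$ has this property. A pseudo-metric $d$ on $G$ is \emph{right-uniformly continuous} if $\sup_{x \in G} d(ux,x) \to 0$ as $u \to e$.

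\begin{lem}\label{lemma:flows} The following hold.
\begin{enumerate}
\item[$(1)$] Every non-trivial flow has a non-trivial metrizable factor.
\item[$(2)$] Let $H \subseteq [0,1]^{G}$ be non-empty, right-uniformly equicontinuous, closed under pointwise limits and invariant under the action $(g\psi)(b) \defeq \psi(bg)$. Then $H$, with the topology of pointwise convergence, is a metrizable flow. Its topology is that of pointwise convergence on any dense subset of $G$.
\end{enumerate} \end{lem}

\begin{proof} (1) Let $F$ be a non-constant continuous function on the flow. The map $g \mapsto F(g\,\cdot)$ is norm-continuous, so the translates of $F$ generate a separable invariant unital $C^{\ast}$-algebra. Its spectrum is the required factor.

(2) The space $H$ is compact by Tychonoff's theorem. Equicontinuity gives the last assertion, and hence metrizability. It also gives continuity of the action, because
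\[ \vert \psi(bg)-\psi_{0}(bg_{0}) \vert \, \leq \, \vert \psi(bg)-\psi(bg_{0}) \vert + \vert \psi(bg_{0})-\psi_{0}(bg_{0}) \vert . \qedhere \]
\end{proof}

A Borel probability measure $\mu$ on $G$ is \emph{fully supported} if $\spt(\mu) = G$, and \emph{non-degenerate} if the semigroup generated by $\spt(\mu)$ is dense. We write $\mu^{n}$ for its convolution powers and
\[ \mathrm{H}_{\mu}(G) \, \defeq \, \Bigl\{ f \in \mathrm{RUCB}(G) \Bigm\vert \forall g \in G \colon \ f(g) = \int f(gh) \, d\mu(h) \Bigr\} \]
for the space of \emph{$\mu$-harmonic} functions. We use the following construction of the Poisson boundary, which builds on work of Prunaru.

\begin{prop}[\cite{ST}, Section~4]\label{proposition:boundary} Let $\mu$ be a Borel probability measure on $G$. With the supremum norm, complex conjugation and the product
\[ (f_{1} \cdot_{\mu} f_{2})(g) \, \defeq \, \lim_{n \to \infty} \int f_{1}(gh)f_{2}(gh) \, d\mu^{n}(h) , \]
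the space $\mathrm{H}_{\mu}(G)$ is a commutative unital $C^{\ast}$-algebra. Left translation turns its spectrum $\Pi_{\mu}(G)$ into a flow. There is a regular Borel probability measure $\hat{\mu}$ on $\Pi_{\mu}(G)$ such that the inverse Gel'fand transform $P \colon \mathrm{C}(\Pi_{\mu}(G)) \to \mathrm{H}_{\mu}(G)$ is given by $PF(g) = \int F(gx) \, d\hat{\mu}(x)$. \end{prop}

The flow $\Pi_{\mu}(G)$ is the \emph{Poisson boundary} of $(G,\mu)$. It is trivial exactly when $\mathrm{H}_{\mu}(G) = \mathbb{C}$. For locally compact groups this is the usual Liouville property, since bounded measurable harmonic functions can be smoothed by convolution on the left.

\begin{definition} The group $G$ is \emph{Choquet--Deny} if $\Pi_{\mu}(G)$ is trivial for every non-degenerate Borel probability measure $\mu$ on $G$. \end{definition}

This is the convention of~\cite{FHTV}. In~\cite{BF}, the support of $\mu$ is only required to generate a dense subgroup.

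\section{Generic proximality and factors of Poisson boundaries}\label{section:generic}

For $s = (s_{1},\ldots,s_{m}) \in G^{m}$, consider the finite set of products without repeated index,
\[ W(s) \, \defeq \, \{ s_{i_{1}} \cdots s_{i_{r}} \mid 0 \leq r \leq m, \ i_{1},\ldots,i_{r} \in \{1,\ldots,m\} \text{ pairwise distinct} \} . \]
It contains $e$ as the empty product.

\begin{definition}\label{definition:generic} A flow $X$ is \emph{generically proximal} if, for every $m \geq 1$ and all non-empty open sets $O \subseteq G^{m}$ and $U,V \subseteq X$, there are $s \in O$, $x \in U$ and $g \in G$ with $gW(s)x \subseteq V$. \end{definition}

\begin{remark}\label{remark:generic} Minimal proximal flows are generically proximal, and so are factors of generically proximal flows. A continuous surjective homomorphism $G \to H$ of Polish groups is open, so it turns every generically proximal $H$-flow into a generically proximal $G$-flow. \end{remark}

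The next proof rests on a classical second-moment argument; see~\cite[Section~3]{BF} for its history.

\begin{prop}\label{proposition:necessity} If $\mu$ is a non-degenerate Borel probability measure on $G$, then $\Pi_{\mu}(G)$ is generically proximal. \end{prop}

\begin{proof} The measure $\bar{\mu} \defeq \sum_{n \geq 1} 2^{-n}\mu^{n}$ is fully supported, and $\mu$-harmonic functions are $\bar{\mu}$-harmonic. If $F \in \mathrm{C}(\Pi_{\mu}(G))$ is non-negative and non-zero, then so is $PF$, and
\[ \int F \, d\hat{\mu} \, = \, PF(e) \, = \, \int PF \, d\bar{\mu} \, > \, 0 . \]
Thus $\hat{\mu}$ gives positive measure to every non-empty open set.

Let $O,U,V$ be as in Definition~\ref{definition:generic}. Choose a non-zero continuous $F \colon \Pi_{\mu}(G) \to [0,1]$ vanishing outside $V$, and put $f \defeq PF$. Take independent random variables $h_{1},h_{2},\ldots$ of law $\mu$, $s_{1},\ldots,s_{m}$ of law $\bar{\mu}$, and $x$ of law $\hat{\mu}$. Put $w_{n} \defeq h_{1} \cdots h_{n}$. The bounded martingale $f(w_{n})$ converges almost surely to some $L$, and $\E L = f(e) > 0$.

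Let $k = s_{i_{1}} \cdots s_{i_{r}}$ with pairwise distinct indices. Its factors are independent, so $k$ has law $\bar{\mu}^{r}$. Hence $\E F'(gkx) = \E PF'(gk) = PF'(g)$ for all $g \in G$ and $F' \in \mathrm{C}(\Pi_{\mu}(G))$. Applying this to $F$ and $F^{2}$, conditionally on $w_{n}$, we obtain
\[ \E \bigl( F(w_{n}kx)-f(w_{n}) \bigr)^{2} \, = \, \E P(F^{2})(w_{n}) - \E f(w_{n})^{2} \, = \, P(F^{2})(e) - \int f^{2} \, d\mu^{n} . \]
This tends to $0$, because $P(F^{2}) = f \cdot_{\mu} f$. Along a subsequence, we therefore have $F(w_{n}kx) \to L$ almost surely for all $k \in W(s)$. The events $\{L > 0\}$, $\{s \in O\}$ and $\{x \in U\}$ are independent and have positive probability. At almost every point of their intersection, $w_{n}W(s)x \subseteq V$ for some $n$. \end{proof}

\begin{thm}\label{theorem:factors} Let $X$ be a metrizable flow of a Polish group $G$. The following are equivalent.
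\begin{enumerate}
\item[$(1)$] $X$ is generically proximal.
\item[$(2)$] $X$ is a factor of $\Pi_{\mu}(G)$ for some fully supported Borel probability measure $\mu$ on $G$.
\item[$(3)$] $X$ is a factor of $\Pi_{\mu}(G)$ for some non-degenerate Borel probability measure $\mu$ on $G$.
\end{enumerate} \end{thm}

\begin{proof} The implication (2)$\Longrightarrow$(3) is clear, and (3)$\Longrightarrow$(1) follows from Proposition~\ref{proposition:necessity} and Remark~\ref{remark:generic}.

(1)$\Longrightarrow$(2). Fix complete compatible metrics on $G$ and $X$. Let $(N_{k})_{k \geq 0}$ and $(V_{n})_{n \geq 1}$ be bases of non-empty open sets of $G$ and $X$, respectively. For $n \geq 1$ put $I_{n} \defeq \{1,\ldots,n\} \times \{0,1\}^{n}$. Call $\alpha = (j,a) \in I_{n}$ \emph{new} if $j = n$ and \emph{old} otherwise. If $\alpha$ is old, put $\alpha' \defeq (j,a\vert_{n-1}) \in I_{n-1}$.

Starting from $U_{1} \defeq X$, we choose at stage $n \geq 1$ non-empty open sets $U_{n+1} \subseteq X$ and $O_{\alpha} \subseteq G$ $(\alpha \in I_{n})$ with the following properties.
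\begin{itemize}
\item[(i)] $\overline{U_{n+1}} \subseteq U_{n}$, and some translate of $U_{n+1}$ lies in $V_{n}$.
\item[(ii)] $\diam O_{\alpha} \leq 1/n$ for all $\alpha \in I_{n}$, and $\overline{O_{\alpha}} \subseteq O_{\alpha'}$ if $\alpha$ is old.
\item[(iii)] $\diam (O_{\alpha_{1}} \cdots O_{\alpha_{r}}U_{n+1}) \leq 1/n$ whenever $0 \leq r \leq n^{2}$ and $\alpha_{1},\ldots,\alpha_{r} \in I_{n}$.
\item[(iv)] If $n = 2^{k}$, then $O_{\alpha} \subseteq N_{k}$ for all new $\alpha \in I_{n}$.
\item[(v)] If $n$ is not a power of $2$, then $O_{\alpha}O_{\alpha_{1}} \cdots O_{\alpha_{r}}U_{n+1} \subseteq U_{n}$ whenever $\alpha \in I_{n}$ is new, $r \geq 0$, and $\alpha_{1},\ldots,\alpha_{r} \in I_{n}$ are old and pairwise distinct.
\end{itemize}
To carry out stage $n$, note that by (1) there is a non-empty open $U \subseteq U_{n}$ with a translate inside $V_{n}$. We pick $y \in U$, $g \in G$ and, for each old $\alpha \in I_{n}$, a point $s_{\alpha} \in O_{\alpha'}$. If $n = 2^{k}$, we only require that $g \in N_{k}$. Otherwise we use (1) to arrange that $gW(s)y \subseteq U_{n}$, where $s$ is the tuple of the points $s_{\alpha}$. Put $s_{\alpha} \defeq g$ for all new $\alpha$. There are finitely many conditions at this stage, so by continuity they hold for all sufficiently small open neighbourhoods $O_{\alpha}$ of $s_{\alpha}$ and $U_{n+1}$ of $y$.

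For $j \geq 1$ and $\omega \in \{0,1\}^{\mathbb{N}}$, property (ii) shows that $\bigcap_{n \geq j} O_{(j,\omega\vert_{n})}$ consists of one point $\sigma(j,\omega)$, which depends continuously on $\omega$. Let $J_{t}$ and $\omega_{t}$ $(t \geq 1)$ be independent random variables, where $\omega_{t}$ is a sequence of fair coin tosses and
\[ \mathbb{P}(J_{t} = n) \, = \, \tfrac{1}{n(n+1)} \qquad (n \geq 1) . \]
Put $h_{t} \defeq \sigma(J_{t},\omega_{t})$ and $w_{t} \defeq h_{1} \cdots h_{t}$, with $w_{0} = e$. The common law $\mu$ of the $h_{t}$ is fully supported by~(iv). By (i) and compactness, we may fix $x \in \bigcap_{n} U_{n}$. Finally, let $\tau_{n} \defeq \min \{ t \mid J_{t} > n \}$.

\smallskip
\textit{Claim 1.} Almost surely there is $n_{0}$ such that, for all $n \geq n_{0}$,
\begin{itemize}
\item[(a)] $\tau_{n} \leq n^{2}$;
\item[(b)] the strings $\omega_{t}\vert_{n}$ with $t \leq n^{2}$ are pairwise distinct;
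\item[(c)] there is at most one $t < \tau_{n}$ with $J_{t} = n$, and there is none if $n$ is a power of $2$.
\end{itemize}

\textit{Proof of Claim 1.} As $\mathbb{P}(J_{t} > n) = \frac{1}{n+1}$, condition (a) fails with probability at most $e^{1-n}$. Condition (b) fails with probability at most $n^{4}2^{-n}$. Since $\mathbb{P}(J_{t} = n \mid J_{t} \geq n) = \frac{1}{n+1}$, the value $n$ occurs at least once before $\tau_{n}$ with probability $\frac{1}{n+1}$, and at least twice with probability $\frac{1}{(n+1)^{2}}$. The former is summable over the powers of $2$, and the latter over all $n$. The Borel--Cantelli lemma applies.

\smallskip
\textit{Claim 2.} Almost surely, $w_{t}x$ converges to a point $\xi \in X$, and $w_{\tau_{n}-1}^{-1}\xi \in U_{n}$ for all $n \geq n_{0}$.

\textit{Proof of Claim 2.} Fix $t$ and put $y_{n} \defeq h_{\tau_{n}} \cdots h_{t}x$, which means $y_{n} = x$ if $\tau_{n} > t$. We show by downward induction that $y_{n} \in U_{n+1}$ for all $n \geq n_{0}$. For large $n$ this holds because $y_{n} = x$. Suppose that $n > n_{0}$ and $y_{n} \in U_{n+1}$. If $\tau_{n-1} = \tau_{n}$ or $\tau_{n-1} > t$, then $y_{n-1} = y_{n} \in U_{n}$. Otherwise,
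\[ y_{n-1} \, = \, h_{p}h_{p+1} \cdots h_{q}y_{n} , \qquad \text{where } p \defeq \tau_{n-1}, \quad q \defeq \min\{t,\tau_{n}-1\} . \]
Here $J_{p} = n$. By (c), $n$ is not a power of $2$, and $J_{i} < n$ for $p < i \leq q$. For $p \leq i \leq q$ we have $h_{i} \in O_{(J_{i},\omega_{i}\vert_{n})}$, and the indices of these sets are pairwise distinct by (a) and (b). So $y_{n-1} \in U_{n}$ by~(v), completing the induction.

It follows that $w_{t}x \in w_{\tau_{n}-1}U_{n+1}$ whenever $n \geq n_{0}$ and $t \geq \tau_{n}$. By (a) and (iii), this set has diameter at most $1/n$. Hence $w_{t}x$ converges, and its limit satisfies $w_{\tau_{n}-1}^{-1}\xi \in \overline{U_{n+1}} \subseteq U_{n}$.

\smallskip
\textit{Claim 3.} The law $\nu$ of $\xi$ satisfies $\mu \ast \nu = \nu$ and $\spt(\nu) = X$.

\textit{Proof of Claim 3.} For each $t \geq 0$, the point $\xi_{t} \defeq w_{t}^{-1}\xi = \lim_{r} h_{t+1} \cdots h_{r}x$ has law $\nu$ and is independent of $h_{1},\ldots,h_{t}$. Taking $t = 1$ gives $\mu \ast \nu = \nu$. As $\mu$ is fully supported, $\spt(\nu)$ is therefore $G$-invariant. Fix $n$. By Claim~2, and since the sets $U_{n}$ decrease, almost surely some $\xi_{t}$ lies in $U_{n+1}$. Hence $\nu(U_{n+1}) > 0$. By (i), $\spt(\nu)$ meets $V_{n}$. This proves the claim.

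\smallskip
Now put $QF(g) \defeq \int F(gy) \, d\nu(y)$ for $F \in \mathrm{C}(X)$ and $g \in G$. By Claim~3, $Q$ maps $\mathrm{C}(X)$ into $\mathrm{H}_{\mu}(G)$. It is linear, unital and equivariant, and it commutes with conjugation. By martingale convergence,
\[ QF(gw_{t}) \, = \, \E \bigl( F(g\xi) \bigm\vert h_{1},\ldots,h_{t} \bigr) \, \longrightarrow \, F(g\xi) \qquad \text{almost surely} . \]
Consequently, for all $F_{1},F_{2} \in \mathrm{C}(X)$ and $g \in G$,
\[ (QF_{1} \cdot_{\mu} QF_{2})(g) \, = \, \lim_{t \to \infty} \E \bigl( QF_{1}(gw_{t}) \, QF_{2}(gw_{t}) \bigr) \, = \, \E \bigl( F_{1}(g\xi)F_{2}(g\xi) \bigr) \, = \, Q(F_{1}F_{2})(g) . \]
So $Q$ is a ${}^{\ast}$-homomorphism. If $QF = 0$, then $\int \vert F \vert^{2} \, d\nu = Q(F\overline{F})(e) = 0$, and $F = 0$ by Claim~3. Thus $Q$ is injective, and its Gel'fand dual is a factor map $\Pi_{\mu}(G) \to X$. \end{proof}

\begin{cor}\label{corollary:proximal} Every metrizable minimal proximal flow of a Polish group is a factor of the Poisson boundary of a fully supported Borel probability measure. \qed \end{cor}

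\section{The Choquet--Deny property}\label{section:cd}

We now express the existence of generically proximal flows by a condition on the group alone. Its name refers to the switching elements of~\cite{FHTV}.

\begin{definition}\label{definition:switching} A pseudo-metric $d$ on $G$ is \emph{switching} if, for all finite $B \subseteq G$, $\epsilon > 0$, $m \geq 1$ and non-empty open $O \subseteq G^{m}$, there are $s \in O$ and $g \in G$ such that
\[ \forall b,b' \in B \ \, \forall u,v \in \{e\} \cup gW(s) \colon \quad d(bu,b'v) \, \geq \, d(b,b') - \epsilon . \]
\end{definition}

In words, two points of $B$ remain as far apart as they were when each either stays put or takes the step $g$ followed by any element of $W(s)$. If $d$ is right-invariant, then $d(bgk,b'gk') = d(b \cdot gk{k'}^{-1}g^{-1},b')$, so the main case of the inequality concerns conjugates of the elements of $W(s)W(s)^{-1}$.

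\begin{lem}\label{lemma:point} A metrizable generically proximal flow $X$ contains a point $x$ such that, for all $m \geq 1$ and non-empty open $O \subseteq G^{m}$ and $V \subseteq X$, there are $s \in O$ and $g \in G$ with $gW(s)x \subseteq V$. In particular, $Gx$ is dense. \end{lem}

\begin{proof} For fixed $O$ and $V$, the points $x$ with this property form a dense open set. Let $O$ and $V$ run through countable bases and apply the Baire category theorem. \end{proof}

\begin{thm}\label{theorem:main} Let $G$ be a Polish group. The following are equivalent.
\begin{enumerate}
\item[$(1)$] $G$ is Choquet--Deny.
\item[$(2)$] $\Pi_{\mu}(G)$ is trivial for every fully supported Borel probability measure $\mu$ on $G$.
\item[$(3)$] Every generically proximal flow of $G$ is trivial.
\item[$(4)$] Every right-uniformly continuous switching pseudo-metric on $G$ is zero.
\end{enumerate} \end{thm}

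\begin{proof} The implication (1)$\Longrightarrow$(2) is clear, and (3)$\Longrightarrow$(1) is Proposition~\ref{proposition:necessity}. If (3) fails, then it fails for a metrizable flow $X$, by Lemma~\ref{lemma:flows}(1) and Remark~\ref{remark:generic}. So (2)$\Longrightarrow$(3) follows from Theorem~\ref{theorem:factors}.

(4)$\Longrightarrow$(3). Let $X$ be a non-trivial generically proximal flow with a compatible metric $d_{X}$, and let $x$ be as in Lemma~\ref{lemma:point}. The pseudo-metric $d(b,b') \defeq d_{X}(bx,b'x)$ is right-uniformly continuous and non-zero. Given $B$, $\epsilon$ and $O$, choose an open $V \ni x$ with $\diam(bV) \leq \epsilon/2$ for all $b \in B$, and then $s \in O$ and $g \in G$ with $gW(s)x \subseteq V$. Then $d(bu,b) \leq \epsilon/2$ for all $b \in B$ and $u \in \{e\} \cup gW(s)$. Hence $d$ is switching.

(3)$\Longrightarrow$(4). Let $d \neq 0$ be right-uniformly continuous and switching. Let $L$ be the compact space of all $1$-Lipschitz functions $(G,d) \to [0,1]$, with the topology of pointwise convergence. For $B$, $\epsilon$ and $O$ as in Definition~\ref{definition:switching}, consider the open set
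\[ R(B,\epsilon,O) \, \defeq \, \{ \psi \in L \mid \exists s \in O \ \exists g \in G \ \forall b \in B \ \forall k \in W(s) \colon \ \vert \psi(bgk)-\psi(b) \vert < \epsilon \} . \]
We claim that it is dense. Let $\psi_{0} \in L$, let $B' \supseteq B$ be finite and non-empty, and let $0 < \eta < \epsilon$. Choose $s$ and $g$ according to Definition~\ref{definition:switching} for $B'$, $\eta$ and $O$. Put $T \defeq \{e\} \cup gW(s)$ and
\[ \psi(y) \, \defeq \, \min \Bigl\{ 1, \ \min_{b \in B', \, u \in T} \bigl( \psi_{0}(b) + d(bu,y) \bigr) \Bigr\} \qquad (y \in G) . \]
Then $\psi \in L$. For $b,b' \in B'$ and $u,v \in T$ we have
\[ \psi_{0}(b) + d(bu,b'v) \, \geq \, \psi_{0}(b) + d(b,b') - \eta \, \geq \, \psi_{0}(b') - \eta , \]
and so $\psi_{0}(b')-\eta \leq \psi(b'v) \leq \psi_{0}(b')$. Thus $\psi$ lies in $R(B,\epsilon,O)$ and is within $\eta$ of $\psi_{0}$ on $B'$. This proves the claim.

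The non-constant functions form a non-empty open subset of $L$. By the Baire category theorem, one of them, say $\psi$, lies in $R(B,\epsilon,O)$ for all finite subsets $B$ of a fixed countable dense subset of $G$, all rational $\epsilon > 0$, and all members $O$ of fixed countable bases of the spaces $G^{m}$. By Lemma~\ref{lemma:flows}(2), the pointwise closure $X$ of the set of right translates of $\psi$ is a flow. It is non-trivial, as $\psi$ is not constant. By the choice of $\psi$, for every neighbourhood $V'$ of $\psi$ in $X$, the tuples $s$ such that $gW(s)\psi \subseteq V'$ for some $g$ are dense in each $G^{m}$.

Let $O \subseteq G^{m}$ and $U,V \subseteq X$ be non-empty and open. Choose $h \in G$ with $h\psi \in V$. The set $O' \defeq \{ t \in G \mid t\psi \in U \}$ is non-empty and open, so there are $(s,t) \in O \times O'$ and $g \in G$ with $gW(s,t)\psi \subseteq h^{-1}V$. Since $W(s)t \subseteq W(s,t)$, we get $hgW(s)(t\psi) \subseteq V$. Hence $X$ is generically proximal. \end{proof}

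Together with Remark~\ref{remark:generic}, this gives the following.

\begin{cor}\label{corollary:strong} Every Choquet--Deny Polish group is strongly amenable, and its Polish quotient groups are Choquet--Deny. \qed \end{cor}

For countable groups, the existence of non-Liouville measures on ICC groups~\cite{FHTV} is thus a consequence of the existence of minimal proximal flows~\cite{FTV}. The criterion also proves positive results quickly. The next one is due to Guivarc'h~\cite{Guivarch} in the locally compact case, and by~\cite{BF} it does not extend to step three.

\begin{cor} Every Polish group which is nilpotent of step at most two is Choquet--Deny. \end{cor}

\begin{proof} Let $X$ be generically proximal, and write $c(s,t) \defeq st(ts)^{-1}$. If some commutator acts non-trivially, then there are non-empty open sets $O \subseteq G^{2}$ and $V \subseteq X$ with $c(s,t)V \cap V = \emptyset$ for all $(s,t) \in O$. But for suitable $(s,t) \in O$, $x$ and $g$, the set $V$ contains both $gtsx$ and $gstx = c(s,t)gtsx$. So all commutators act trivially. The same argument, applied to $gx$ and $gsx = sgx$, now shows that $G$ acts trivially. By generic proximality, any two non-empty open subsets of $X$ then meet, and $X$ is trivial. \end{proof}

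\section{Groups without a complete left-invariant metric}\label{section:cli}

A Polish group is \emph{CLI} if it admits a complete compatible left-invariant metric. This class is closed under passing to closed subgroups. It contains none of $\mathrm{Sym}(\mathbb{N})$, $\mathrm{Aut}(\mathbb{Q},{\leq})$, $\mathrm{U}(\ell^{2})$ and $\mathrm{Homeo}_{+}[0,1]$. We will use the standard fact that a sequence $(g_{n})$ in a Polish group converges if both $(g_{n})$ and $(g_{n}^{-1})$ are Cauchy for a compatible left-invariant metric; see~\cite[Chapter~2]{GaoBook}.

In the next two lemmas, $G$ is not CLI and $d$ is a compatible left-invariant metric on $G$. Let $Y$ be the completion of $(G,d)$, on which $G$ acts isometrically from the left. Let $S$ be the closure of $G$ in the space of isometric embeddings $Y \to Y$, with the topology of pointwise convergence. It is closed under composition.

\begin{lem}\label{lemma:avoid} There is $\delta > 0$ such that, for every finite $A \subseteq Y$, some $p \in S$ satisfies $d(a,pY) > \delta$ for all $a \in A$. \end{lem}

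\begin{proof} Let $(g_{n})$ be a $d$-Cauchy sequence without a limit in $G$. For each $k \in G$, the sequence $(g_{n}k)$ is Cauchy, since conjugation by $k$ is continuous. So $(g_{n})$ converges pointwise on $Y$ to some $q \in S$. The set $qY$ is complete, hence closed. Suppose it contained $e$. Then for each $\epsilon > 0$ there would be $k \in G$ with $d(k,g_{n}^{-1}) = d(g_{n}k,e) < \epsilon$ for all large $n$. Thus $(g_{n}^{-1})$ would be Cauchy, and $(g_{n})$ would converge in $G$. Therefore $\delta \defeq \frac{1}{4}d(e,qY) > 0$. For $y \in Y$, choose $k \in G$ with $d(k,y) < \delta$ and put $q_{y} \defeq kq$. Then $d(y,q_{y}Y) > 3\delta$.

We argue by induction on $\vert A \vert$, the empty set being trivial. Suppose that $p$ works for $A$, and let $a \in Y$. If $d(a,pY) > \delta$, then $p$ works for $A \cup \{a\}$. Otherwise, pick $y \in Y$ with $d(a,py) < 2\delta$. Then $d(a,pq_{y}Y) > 3\delta - 2\delta = \delta$. As $pq_{y}Y \subseteq pY$, the embedding $pq_{y}$ works for $A \cup \{a\}$. \end{proof}

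For a word $w = i_{1} \cdots i_{r}$ over $\{1,\ldots,m\}$ and $s \in G^{m}$, put $w(s) \defeq s_{i_{1}} \cdots s_{i_{r}}$.

\begin{lem}\label{lemma:separate} Let $\delta$ be as in Lemma~\ref{lemma:avoid}. For every finite $A \subseteq G$ and every non-empty open $O \subseteq G^{m}$, there are $s \in O$ and $g \in G$ such that the set $A$ and the sets $w(s)gA$, where $w$ runs through the words of length at most $m$, are pairwise at distance greater than $\delta/2$. \end{lem}

\begin{proof} Number the words by $n(\emptyset) \defeq 0$ and $n(iw) \defeq m \, n(w)+i$. This is a bijection from the words of length at most $m$ onto $\{0,\ldots,M\}$, where $M \defeq m + m^{2} + \cdots + m^{m}$. Pick $t \in O$. Choose $\epsilon > 0$ such that $(2mM+1)\epsilon < \delta/2$ and such that $O$ contains every $s$ with $\max_{i} d(s_{i},t_{i}) \leq M\epsilon$.

For finite $C,D \subseteq G$, say that $C$ is \emph{free over} $D$ if there is $p \in S$ with
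\[ d(py,y) < \epsilon \quad (y \in D), \qquad\qquad d(c,pY) > \delta \quad (c \in C) . \]
In this case, the distance between $C$ and $D$ exceeds $\delta - \epsilon$.

\smallskip
\textit{Claim.} Let $C$ be free over $D$, let $E \subseteq G$ be finite, and let $h \in G$. Then there is $h' \in G$ such that $h'C$ is free over $E$ and $d(h'y,hy) < \epsilon$ for all $y \in D$.

\textit{Proof of the Claim.} Let $p$ witness that $C$ is free over $D$. Choose $k \in G$ so close to $p$ that $d(ky,y) < \epsilon$ for $y \in D$ and $d(ky,py) < \epsilon$ for $y \in h^{-1}E$. Put $h' \defeq hk^{-1}$ and $p' \defeq h'ph^{-1}$. For $y \in D$ we have $d(h'y,hy) = d(y,ky) < \epsilon$. For $y \in E$ we have $d(p'y,y) = d(ph^{-1}y,kh^{-1}y) < \epsilon$. Finally, $d(h'c,p'Y) = d(c,pY) > \delta$ for $c \in C$. This proves the Claim.

\smallskip
We construct points $a_{N} \in G$ for $a \in A$ and $0 \leq N \leq M$ such that
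\[ A_{N} \defeq \{ a_{N} \mid a \in A \} \quad \text{is free over} \quad D_{N} \defeq \{e\} \cup A \cup A_{0} \cup \cdots \cup A_{N-1} , \]
and we modify $t$ along the way. By Lemma~\ref{lemma:avoid}, $A$ is free over $\emptyset$. So the Claim gives $g \in G$ such that $gA$ is free over $D_{0}$, and we put $a_{0} \defeq ga$. At step $N = 1,\ldots,M$, write $N = mn+i$ with $1 \leq i \leq m$, and note that $n < N$. Apply the Claim to $C = A_{n}$, $D = D_{n}$, $E = D_{N}$ and the current value $h$ of $t_{i}$. Replace $t_{i}$ by the resulting element $h'$, and put $a_{N} \defeq h'a_{n}$.

Let $s$ be the final value of $t$. Every $D_{n}$ contains $e$, so each step changes one entry of $t$ by less than $\epsilon$. Hence $s \in O$. After step $mn+i$, the entry $t_{i}$ is changed only at steps $mn'+i$ with $n' > n$, and then $A_{n} \subseteq D_{n'}$. Therefore $d(s_{i}a_{n},a_{mn+i}) \leq M\epsilon$ for all $a \in A$. By left invariance and induction on the length of $w$,
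\[ d\bigl( w(s)ga, \, a_{n(w)} \bigr) \, \leq \, mM\epsilon \]
for all $a \in A$ and all words $w$ of length at most $m$. The sets $A,A_{0},\ldots,A_{M}$ are pairwise at distance greater than $\delta-\epsilon$. So the sets in the statement are pairwise at distance greater than $\delta - \epsilon - 2mM\epsilon > \delta/2$. \end{proof}

\begin{thm}\label{theorem:cli} Let $G$ be a Polish group which is not CLI. Then there is a fully supported Borel probability measure $\mu$ on $G$ such that $G$ acts faithfully on $\Pi_{\mu}(G)$. In particular, every Choquet--Deny Polish group is CLI. \end{thm}

\begin{proof} With $d$ and $\delta$ as above, $r(x,y) \defeq \min \{ 1, \frac{2}{\delta}d(x^{-1},y^{-1}) \}$ is a compatible right-invariant metric on $G$. By Lemma~\ref{lemma:flows}(2), the $1$-Lipschitz functions $(G,r) \to [0,1]$ form a metrizable flow $L$. The action on $L$ is faithful, since only $e$ fixes the function $r(\,\cdot\,,e)$. By Theorem~\ref{theorem:factors}, it suffices to show that $L$ is generically proximal.

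Let $O \subseteq G^{m}$ and $U,V \subseteq L$ be non-empty and open. Pick $\psi_{1} \in U$ and $\psi_{2} \in V$. There is a non-empty finite $B \subseteq G$ such that every member of $L$ which agrees with $\psi_{1}$ (resp.,~$\psi_{2}$) on $B$ lies in $U$ (resp.,~$V$). Apply Lemma~\ref{lemma:separate} to $B^{-1}$ and the coordinatewise inverse of $O$, and take inverses. This gives $s \in O$ and $g \in G$ such that $B$ and the sets $Bgk$, for $k \in W(s)$, are pairwise at $r$-distance $1$. On the union of these sets, define
\[ \psi(b) \defeq \psi_{1}(b), \qquad \psi(bgk) \defeq \psi_{2}(b) \qquad (b \in B, \ k \in W(s)) . \]
This function is $1$-Lipschitz on each of the sets, by right invariance, and hence on their union. So it extends to some $\psi \in L$. By construction, $\psi \in U$ and $gW(s)\psi \subseteq V$. \end{proof}

Thus strong amenability does not imply the Choquet--Deny property for Polish groups: $\mathrm{Aut}(\mathbb{Q},{\leq})$ has no non-trivial minimal flow at all~\cite{Pestov}. Gao~\cite{Gao} showed that the automorphism group of a countable structure is CLI if and only if the Scott sentence of the structure has no uncountable model. This gives a model-theoretic source of non-trivial boundaries.

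\begin{cor} If the Scott sentence of a countable structure has an uncountable model, then the automorphism group of the structure is not Choquet--Deny. This applies to every countably infinite $\omega$-categorical structure. \qed \end{cor}

\section{SIN groups and unitary groups}\label{section:sin}

A Polish group is \emph{SIN} if $e$ has a basis of conjugation-invariant neighbourhoods, or equivalently if the group has a compatible bi-invariant metric. Such groups are CLI, so Theorem~\ref{theorem:cli} says nothing about them. Here, however, generic tuples can be dispensed with. A \emph{length function} is a map $\rho \colon G \to [0,\infty)$ with $\rho(e) = 0$, $\rho(z^{-1}) = \rho(z)$ and $\rho(zz') \leq \rho(z)+\rho(z')$.

\begin{thm}\label{theorem:sin} Let $G$ be a Polish SIN group. The following are equivalent.
\begin{enumerate}
\item[$(1)$] $G$ is not Choquet--Deny.
\item[$(2)$] There is a continuous length function $\rho \neq 0$ on $G$ such that, for all finite $B \subseteq G$ and $\epsilon > 0$, some $g \in G$ satisfies
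\begin{equation}\label{equation:sin}
\forall z \in B \ \, \forall u,v \in \{e\} \cup gB \colon \quad \rho(u^{-1}zv) \, \geq \, \rho(z) - \epsilon .
\end{equation}
\end{enumerate} \end{thm}

\begin{proof} (2)$\Longrightarrow$(1). The pseudo-metric $d(b,b') \defeq \rho(b^{-1}b')$ is right-uniformly continuous, as $G$ is SIN. To see that it is switching, take any $s \in O$ and apply~\eqref{equation:sin} to $B^{-1}B \cup W(s)$. Now use Theorem~\ref{theorem:main}.

(1)$\Longrightarrow$(2). By Theorem~\ref{theorem:main} and Lemma~\ref{lemma:flows}(1), there is a non-trivial generically proximal flow $X$ with a compatible metric $d_{X}$. Let $x$ be as in Lemma~\ref{lemma:point}. We first show that, for each finite $B = \{b_{1},\ldots,b_{m}\}$ and each open $V \ni x$, some $g$ satisfies $gBx \subseteq V$. Choose an open $V' \ni x$ and a conjugation-invariant open $N \ni e$ with $NV' \subseteq V$. There are $s_{i} \in N^{-1}b_{i}$ and $g \in G$ with $gs_{i}x \in V'$ for all $i$. Then $gb_{i}x \in gNs_{i}x = Ngs_{i}x \subseteq V$.

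Now $\rho(z) \defeq \sup_{a \in G} d_{X}(ax,azx)$ is a length function, and it is non-zero because $x$ is not fixed. It is continuous, since $azx = (aza^{-1})ax$ and $G$ is SIN. Let $B$ and $\epsilon$ be given. For $z \in B$ choose $a_{z}$ with $d_{X}(a_{z}x,a_{z}zx) > \rho(z)-\epsilon$. By continuity, there is an open $V \ni x$ such that $d_{X}(a_{z}y,a_{z}zy') > \rho(z)-\epsilon$ for all $z \in B$ and $y,y' \in V$. Take $g$ with $gBx \subseteq V$. For $u,v \in \{e\} \cup gB$, the choice $a = a_{z}u$ gives
\[ \rho(u^{-1}zv) \, \geq \, d_{X}(a_{z}ux,a_{z}zvx) \, > \, \rho(z)-\epsilon . \qedhere \]
\end{proof}

Taking $u = g$ in~\eqref{equation:sin}, we see that a length function as in Theorem~\ref{theorem:sin} satisfies
\begin{equation}\label{equation:single}
\sup_{g \in G} \, \min_{c \in C} \, \rho(g^{-1}zgc) \, \geq \, \rho(z) \qquad (z \in G, \ C \subseteq G \text{ finite and non-empty}) .
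\end{equation}
That is, the conjugacy class of $z$ cannot be covered by finitely many $\rho$-balls of radius less than $\rho(z)$. For discrete groups we recover the known classification.

\begin{cor}[\cite{Jaworski,FHTV}] A countable discrete group $G$ is Choquet--Deny if and only if it has no ICC quotient. \end{cor}

\begin{proof} Let $Q$ be an ICC quotient. Let $\rho(z)$ be $1$ if $z$ is non-trivial in $Q$, and $0$ otherwise. The images in $Q$ of the elements $g$ violating~\eqref{equation:sin} lie in finitely many cosets of the trivial subgroup and of centralizers of non-trivial elements. All these subgroups have infinite index, so the cosets do not cover $Q$, by Neumann's lemma~\cite{Neumann}.

Conversely, let $\rho$ be as in Theorem~\ref{theorem:sin}, and let $N \neq G$ be the normal core of the subgroup $\{\rho = 0\}$. Every element outside $N$ has a conjugate $z$ with $\rho(z) > 0$. By~\eqref{equation:single}, the conjugacy class of $z$ in $G/N$ is infinite. So $G/N$ is ICC. \end{proof}

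Let $(\Omega,\lambda)$ be a standard probability space and $K$ a compact metrizable group. The group $L^{0}(\lambda,K)$ of classes of measurable maps $\Omega \to K$, with the topology of convergence in measure, is a Polish SIN group.

\begin{cor}\label{corollary:maps} The group $L^{0}(\lambda,K)$ is Choquet--Deny. \end{cor}

\begin{proof} Let $\rho$ be a continuous length function satisfying~\eqref{equation:single}. We show that $\rho = 0$. Fix a compatible bi-invariant metric $d_{K}$ on $K$, a number $\eta > 0$ and a finite $\eta$-dense set $D \subseteq K$. For $z \in L^{0}(\lambda,K)$ put $E(z) \defeq \{ t \in \Omega \mid d_{K}(z(t),e) > \eta \}$. For $\kappa \in D$, let $c_{\kappa}$ be equal to $\kappa^{-1}$ on $E(z)$ and to $e$ elsewhere.

For every $g$ we have $E(g^{-1}zg) = E(z)$, and there is $\kappa \in D$ such that $g^{-1}zg$ is within $\eta$ of $\kappa$ on a subset of $E(z)$ of measure at least $\lambda(E(z))/\vert D \vert$. For this $\kappa$,
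\[ \lambda \bigl( E(g^{-1}zgc_{\kappa}) \bigr) \, \leq \, \bigl( 1-\tfrac{1}{\vert D \vert} \bigr) \lambda(E(z)) . \]
By~\eqref{equation:single}, we can thus reduce $\lambda(E(z))$ by a fixed factor while lowering $\rho(z)$ as little as we wish. After finitely many repetitions, we reach $z_{\eta}$ with $\lambda(E(z_{\eta})) \leq \eta$ and $\rho(z_{\eta}) \geq \rho(z)-\eta$. As $\eta \to 0$, the elements $z_{\eta}$ converge to $e$ in measure. So $\rho(z) = 0$. \end{proof}

\begin{remark} Let $\lambda$ be Lebesgue measure on $[0,1]$ and $K = A_{5}$. Since $A_{5}$ is simple and non-abelian, every closed normal subgroup of $L^{0}(\lambda,A_{5})$ consists of all maps supported on some measurable set. So every non-trivial Hausdorff quotient is isomorphic to the group itself, in which no non-trivial conjugacy class is precompact. Hence the ICC criterion does not extend to SIN groups by merely replacing `finite' with `precompact'. \end{remark}

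To produce length functions, we use a standard fact about weak mixing.

\begin{lem}\label{lemma:mixing} Let $M$ be a $\mathrm{II}_{1}$ factor with trace $\tau$, let $C \subseteq M$ be finite, and let $\eta > 0$. There is a unitary $g \in M$ with
\[ \vert \tau(g^{\ast}zgc)-\tau(z)\tau(c) \vert < \eta \quad \text{and} \quad \vert \tau(zgc) \vert < \eta \qquad (z,c \in C) . \]
\end{lem}

\begin{proof} Let $\pi$ be the representation of $\mathrm{U}(M)$ on $(L^{2}(M) \ominus \mathbb{C}) \oplus L^{2}(M)$, by conjugation on the first summand and left multiplication on the second. As $M$ is a factor, $\pi$ has no non-zero invariant vector. The quantities to be made small are absolute values of coefficients $\langle \pi(g)\zeta,\zeta' \rangle$, with $\zeta,\zeta'$ in a finite set $Z$.

Every neighbourhood of $1$ in $\mathrm{U}(M)$ contains the subgroups $\mathrm{U}(pMp)+(1-p)$ for all projections $p$ of sufficiently small trace. These generate $\mathrm{U}(M)$, since each unitary lies in a diffuse abelian subalgebra. Finite-dimensional unitary groups have no small subgroups. So every finite-dimensional subrepresentation of $\pi$ is trivial, and hence zero.

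Suppose that no $g$ works, and let $T$ be the sum of the operators $\langle \,\cdot\,,\zeta \rangle \zeta$ for $\zeta \in Z$. Then $\mathrm{Tr}(\pi(g)T\pi(g)^{\ast}T) \geq \eta^{2}$ for all $g$. The element of least Hilbert--Schmidt norm in the closed convex hull of the operators $\pi(g)T\pi(g)^{\ast}$ is therefore a non-zero positive compact operator commuting with $\pi$. It has a non-zero finite-dimensional eigenspace, which is invariant. This is a contradiction. \end{proof}

\begin{cor}\label{corollary:unitary} Let $M$ be a von Neumann algebra with separable predual. Its unitary group $\mathrm{U}(M)$, with the strong operator topology, is Choquet--Deny if and only if $M$ is finite of type~$\mathrm{I}$. \end{cor}

\begin{proof} We use the type decomposition and the central decomposition of $M$; see~\cite[Chapters~IV and~V]{Takesaki}. If $M$ is not finite, it has a non-zero properly infinite summand. Then $\mathrm{U}(M)$ contains a closed copy of $\mathrm{U}(\ell^{2})$, so it is not CLI, and Theorem~\ref{theorem:cli} applies.

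If $M$ is finite of type~I, then $M \cong \prod_{n} L^{\infty}(\Omega_{n}) \otimes \mathrm{M}_{n}(\mathbb{C})$ for a measurable partition $(\Omega_{n})_{n \geq 1}$ of a standard probability space $(\Omega,\lambda)$. So $\mathrm{U}(M)$ is a quotient of $L^{0}(\lambda,\prod_{n} \mathrm{U}(n))$. It is Choquet--Deny by Corollaries~\ref{corollary:maps} and~\ref{corollary:strong}.

In the remaining case, $M$ has a non-zero summand of type $\mathrm{II}_{1}$, and by Corollary~\ref{corollary:strong} we may assume that $M$ itself is of this type. Then $\mathrm{U}(M)$ is SIN. Write $M = \int^{\oplus} M_{t} \, d\lambda(t)$, with $\lambda$ a probability measure and $\mathrm{II}_{1}$ factors $(M_{t},\tau_{t})$. Let $\rho(z)$ be the $L^{2}$-distance from $z$ to the group of central unitaries, so that
\[ \rho(z)^{2} \, = \, 2 - 2\int \vert \tau_{t}(z(t)) \vert \, d\lambda(t) . \]
This is a non-zero, continuous, conjugation-invariant length function on $\mathrm{U}(M)$.

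There is a sequence of unitaries $g_{k} \in M$ such that $\{ g_{k}(t) \mid k \in \mathbb{N} \}$ is dense in $\mathrm{U}(M_{t})$ for almost every $t$. Indeed, one may take the elements $\exp(ia)$, where $a$ runs through the self-adjoint part of a countable strongly dense ${}^{\ast}$-subalgebra over $\mathbb{Q}(i)$. Let $B \subseteq \mathrm{U}(M)$ be finite, put $C \defeq B \cup B^{-1} \cup BB^{-1}$, and let $\eta > 0$. Let $g(t)$ be the first $g_{k}(t)$ satisfying the inequalities of Lemma~\ref{lemma:mixing} for $\{ c(t) \mid c \in C \}$. This defines a unitary $g \in M$, and for all $z,c \in C$ we get
\[ \rho(g^{-1}zgc)^{2} \, \geq \, \rho(z)^{2} - 2\eta , \qquad \rho(zgc)^{2} \, \geq \, 2-2\eta \, \geq \, \rho(z)^{2}-2\eta . \]
Since $\rho$ is symmetric and conjugation-invariant, these inequalities give all cases of~\eqref{equation:sin} once $\eta$ is small enough. By Theorem~\ref{theorem:sin}, $\mathrm{U}(M)$ is not Choquet--Deny. \end{proof}

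\begin{remark} Two points are left open. The non-Liouville measures of~\cite{FHTV,BF} can be chosen symmetric, and we do not know whether this is possible on every Polish group which is not Choquet--Deny. Moreover, the pseudo-metric in Theorem~\ref{theorem:main}(4) can be taken right-invariant for groups which are not CLI and left-invariant for SIN groups, but we have no invariant form of the criterion for the remaining groups. In particular, we have not rederived the explicit condition of~\cite{BF} for connected Lie groups. \end{remark}

\end{document}
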